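\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Coalg}{Coalg}
\DeclareMathOperator{\Bialg}{Bialg}
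\DeclareMathOperator{\CAlg}{CAlg}

\begin{document}
\title{Morphisms of Chain Bialgebras and Integral Homotopy Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every connected space $X$ is determined up to weak equivalence by the bialgebra of integral chains on $\Omega X$, taken with its $A_\infty$-product and $E_\infty$-coproduct. There is no hypothesis of nilpotence or finite type. We compute the space of morphisms between two such bialgebras and show that each morphism is chain homotopic to one induced by a map of spaces. We remove the finite type hypothesis from Mandell's theorem on integral homotopy type and prove a conjecture of Rivera, Wierstra and Zeinalian. We construct an ordinary commutative ring $R$ over which the chain functor is fully faithful on nilpotent spaces of finite type, and show that no ring has this property for all simply connected spaces.
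\end{abstract}

\maketitle

\section{Introduction}

This paper starts from the loop space invariants of Saneblidze and Umble \cite{SU} (see also \cite{SU2}) and uses the language of \cite{HA}. Let $X$ be a pointed connected space, and let $\Z[\Omega X]$ denote the integral singular chains on its loop space. Composition of loops and the diagonal map induce a product and a coproduct
\[
\Z[\Omega X]\otimes\Z[\Omega X]\longrightarrow\Z[\Omega X]\longrightarrow\Z[\Omega X]\otimes\Z[\Omega X].
\]
The Transfer Theorem of \cite{SU} turns this DG bialgebra into an $A_\infty$-bialgebra structure on a free resolution of $H_*(\Omega X)$, and the examples given there show that, modulo $2$, the transferred operations reflect certain Steenrod squares of $X$. It is natural to ask whether a bialgebra of this kind can detect the whole homotopy type. An $A_\infty$-coproduct is not enough (Example \ref{incomplete}). But a coproduct induced by a diagonal map is cocommutative up to all higher homotopies, and we prove that these homotopies are the only missing information.

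Accordingly, a \emph{bialgebra} in this paper has an $A_\infty$-product and a compatible $E_\infty$-coproduct, and its morphisms preserve both up to coherent homotopy (Definition \ref{bialg}). Given a pointed connected space $Y$, let $Y\to Y^\natural$ be the map obtained by completing each component of $\Omega Y$ at all primes and delooping. This map is an isomorphism on fundamental groups. Our main result is:\smallskip

\noindent\textbf{Theorem} \ref{main}. \textit{Let $X$ and $Y$ be arbitrary pointed connected spaces.}

\begin{enumerate}
\item[\textit{(i)}] (Classification) \textit{The space of bialgebra morphisms $\Z[\Omega X]\to\Z[\Omega Y]$ is naturally equivalent to the space of pairs $(f,\gamma)$, where $f:X\to Y$ is a pointed map and $\gamma$ is a pointed homotopy from the composite $X\to Y\to Y^\natural$ to itself.}

\item[\textit{(ii)}] (Realization) \textit{The morphism corresponding to $(f,\gamma)$ is chain homotopic to $\Z[\Omega f]$, and it is the morphism $\Z[\Omega f]$ when $\gamma$ is constant.}

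\item[\textit{(iii)}] (Completeness) \textit{$X$ and $Y$ are weakly equivalent if and only if $\Z[\Omega X]$ and $\Z[\Omega Y]$ are equivalent as bialgebras.}\smallskip
\end{enumerate}

Algebraic models over a field go back to Quillen \cite{Quillen} and Sullivan \cite{Sullivan} in characteristic $0$, and to Goerss \cite{Goerss} and Mandell \cite{M1} in characteristic $p$. Over $\Z$, Mandell \cite{M2} proved that the $E_\infty$-algebra of cochains determines a space that is \emph{nilpotent} and of \emph{finite type}. The form of the answer in (i), and the plan of reaching it through an arithmetic square, are his. Bachmann and Burklund \cite{BB} removed the finite type hypothesis over a separably closed field of characteristic $p$, and Riedel \cite{Riedel} studied the lifts of the resulting coalgebras to Witt vectors. Rivera, Wierstra and Zeinalian \cite{RWZ} treated arbitrary fundamental groups over a field (see also \cite{RR}). They conjectured the corresponding statement over $\Z$ and proved it when the universal cover has finite type. That condition already fails for $S^1\vee S^2$, so Theorem \ref{main} goes beyond these results even for finite complexes.

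Two difficulties appear over $\Z$ in the absence of finite type. The space of group-like elements of a coalgebra does not commute with filtered colimits, so one cannot simply pass to the limit from finite complexes. And completion is only lax monoidal, so a coalgebra has no arithmetic square of coalgebras. We therefore define group-like elements relative to a lax monoidal functor, and fracture the functor instead of the coalgebra. We compute the $p$-adic corner from Mandell's theorem for $K(\Z/p,n)$ by a countability argument, and the two rational corners by a weight argument.

Section 7 contains the applications. We prove the conjecture of \cite{RWZ} (Theorem \ref{simplicial}). We then construct a commutative ring $R$ that does for integral homotopy theory what $\Q$ and $\overline{\F}_p$ do for its rational and $p$-adic parts: on nilpotent spaces of finite type, chains and cochains over $R$ are fully faithful (Theorem \ref{ring}). The fully faithful integral models known to us use structure beyond an $E_\infty$-(co)product, namely a coaction of the comonad defined by Eilenberg--Mac Lane spaces \cite{BH}, a trivialization of Frobenius \cite{Yuan}, or binomial operations \cite{Horel}, \cite{Antieau}, \cite{KSZ} (see also \cite{Toen}). Lastly, we show that no ring gives a fully faithful chain functor on all simply connected spaces (Theorem \ref{nogo}).

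Section 2 fixes notation for coalgebras, bialgebras and completions. Section 3 introduces relative points, which we compute for Eilenberg--Mac Lane spaces in Section 4. Section 5 assembles the integral points of a chain coalgebra, Section 6 deduces Theorem \ref{main}, and Section 7 gives the applications and examples.

\section{Coalgebras and Bialgebras}

We work with $\infty$-categories, and all limits and tensor products are derived. A \emph{ring} is an ordinary commutative ring with unity. Let $\cS$ be the category of spaces, let $\cD(A)$ be the derived category of a ring $A$, and let $\cD=\cD(\Z)$. We write $A[Y]\in\cD(A)$ for the chains on $Y$ and $A^Y$ for the $E_\infty$-algebra of cochains. The category of $E_\infty$-algebras over $A$ is $\CAlg_A$, the right adjoint of $\Z[-]$ is $\Omega^\infty:\cD\to\cS$, and the free loop space of $Y$ is $\cL Y$.

Let $\cF$ be the opposite of a skeleton of the category of finite sets, with the symmetric monoidal structure given by disjoint union.

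\begin{definition}
\label{bialg}A \textbf{coalgebra} in a symmetric monoidal category $\cV$ is a symmetric monoidal functor $\cF\to\cV$, written $I\mapsto D^{\otimes I}$. Equivalently, it is a commutative algebra in $\cV^{op}$. Coalgebras form a category $\Coalg(\cV)$, and we set $\Coalg_A=\Coalg(\cD(A))$. A \textbf{bialgebra} over $A$ is a monoid in $\Coalg_A$, i.e., a simplicial object $H_\bullet$ whose Segal maps $H_n\to H_1^{\times n}$ are equivalences for $n\geq0$. Bialgebras form a full subcategory $\Bialg_A$ of the simplicial objects.
\end{definition}

Finite products in $\Coalg(\cV)$ are tensor products, colimits are computed in $\cV$, and $\Coalg(\cS)\simeq\cS$ (see \cite[Sections 2.4.3 and 3.2]{HA}). Thus $A[-]:\cS\to\Coalg_A$ preserves finite products and colimits, and its right adjoint is $\Map_{\Coalg_A}(A,-)$. In particular, the simplicial space $(\Omega X)^\bullet$ defines the bialgebra $A[\Omega X]$.

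The \emph{completion} of $M\in\cD$ is $C(M)=\widehat M=\prod_p\lim_rM/p^r$. The functor $C$ is exact and lax symmetric monoidal, and it preserves connective objects. The arithmetic square
\begin{equation}
\begin{array}{ccc}
M & \longrightarrow & \widehat M\\
\downarrow &  & \downarrow\\
\Q\otimes M & \longrightarrow & \Q\otimes\widehat M
\end{array}
\label{square}
\end{equation}
is a pullback of lax symmetric monoidal functors of $M$.

We use the following facts from \cite{BK} (see also \cite{MP}). Let $\Bbbk$ be $\Z$ or $\F_p$. A pointed connected space $Y$ has a cosimplicial resolution $Y\to\Bbbk^{\bullet+1}Y$ whose terms are connected simplicial $\Bbbk$-modules, and this resolution becomes split after applying $\Bbbk[-]$. If $Y$ has finite type, i.e., finitely generated homology groups, so do the terms. The space $Y$ is \emph{$\Bbbk$-complete} if $Y\simeq\Tot\Bbbk^{\bullet+1}Y$.

Suppose that $Y$ is connected and nilpotent. Then $Y$ is $\Z$-complete, and the space $Y_p=\Tot\F_p^{\bullet+1}Y$ is connected and $\F_p$-complete. Set $\widehat Y=\prod_pY_p$. Both maps $Y\to\widehat Y\to Y_p$ are $\F_p$-homology isomorphisms. If the groups $\pi_nY$ are free abelian, then $\pi_n\widehat Y$ is the completion of $\pi_nY$. The functor $Y\mapsto\widehat Y$ does not depend on base points and preserves finite products. We extend it componentwise to spaces with nilpotent components.

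\section{Relative Points}

\begin{definition}
A \textbf{coefficient functor} is a lax symmetric monoidal functor $\Lambda:\cD\to\cD$ together with a monoidal transformation $\Id\to\Lambda$. It is \textbf{admissible} if it is exact and preserves connective objects, and \textbf{rational} if its values are rational complexes.
\end{definition}

A ring $A$ defines the admissible functor $A\otimes-$, which we also denote by $A$. Completion is admissible, and if $\Lambda$ is admissible, so is $\Q\Lambda=\Q\otimes\Lambda(-)$.

\begin{definition}
Given a coefficient functor $\Lambda$ and $D\in\Coalg_\Z$, consider the lax symmetric monoidal functor
\[
E_D:\cF\to\cS,\qquad E_D(I)=\Omega^\infty\Lambda(D^{\otimes I}).
\]
The space $P_\Lambda(D)$ of \textbf{points of $D$ relative to $\Lambda$} is the space of monoidal transformations $*\to E_D$, where $*$ is the constant functor.
\end{definition}

Thus a point is a coherently group-like element of $\Lambda(D)$, although $\Lambda(D)$ need not be a coalgebra. Let $\cF^\otimes$ be the category of operators of $\cF$. It is a countable ordinary category whose objects are finite sequences $(I_1,\ldots,I_m)$ of finite sets.

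\begin{proposition}
\label{points}Let $\Lambda$ be a coefficient functor, and let $D\in\Coalg_\Z$.

\begin{enumerate}
\item[\textit{(i)}] Naturally in $\Lambda$ and $D$,
\begin{equation}
P_\Lambda(D)\simeq\lim_{(I_1,\ldots,I_m)\in\cF^\otimes}E_D(I_1)\times\cdots\times E_D(I_m).
\label{limit}
\end{equation}

\item[\textit{(ii)}] For a ring $A$ we have $P_A(D)\simeq\Map_{\Coalg_A}(A,A\otimes D)$.

\item[\textit{(iii)}] $P_\Lambda$ preserves finite products.

\item[\textit{(iv)}] Let $\bar E_D(I)$ be the fiber of the counit $E_D(I)\to\Omega^\infty\Lambda(\Z)$ over $1$. Then $\bar E_D$ is lax symmetric monoidal, and $P_\Lambda(D)$ is the space of monoidal transformations $*\to\bar E_D$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite[Proposition 2.4.1.7]{HA}, lax symmetric monoidal functors $\cV\to\cS$ form the full subcategory of those functors $\cV^\otimes\to\cS$ that send sequences to products. Maps out of the constant functor form the limit, which proves (i).

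The functor $\cD^\otimes\to\cS$ associated with $\Omega^\infty\Lambda$ classifies a left fibration $\mathcal E^\otimes\to\cD^\otimes$. Here $\mathcal E$ is the symmetric monoidal category of pairs $(M,x)$ with $x\in\Omega^\infty\Lambda(M)$. The limit (\ref{limit}) is the space of lifts of $D:\cF^\otimes\to\cD^\otimes$ to $\mathcal E^\otimes$, and every such lift is symmetric monoidal. Hence $P_\Lambda$ classifies the left fibration $\Coalg(\mathcal E)\to\Coalg_\Z$. The same argument applies to the functor $\Map(A,-)$ on $\cD(A)$. In that case $\mathcal E=\cD(A)_{A/}$, whose coalgebras are the coalgebras under $A$. This proves (ii).

The projection $\Coalg(\mathcal E)\to\Coalg_\Z$ preserves finite products, since these are tensor products. So the product of points is a section of
\[
P_\Lambda(D_1\otimes D_2)\to P_\Lambda(D_1)\times P_\Lambda(D_2),\qquad x\mapsto(x_1,x_2).
\]
The canonical map $(D_1\otimes D_2,x)\to(D_1,x_1)\times(D_2,x_2)$ lies over the identity. It is therefore an equivalence, and the section is an inverse. Likewise, each $(\Z,x)$ has a unique map to the terminal object, so $P_\Lambda(\Z)$ is contractible. This proves (iii). Finally, $\bar E_D$ is the pullback of $E_D\to E_\Z$ along the unique point $*\to E_\Z$, and (iv) follows.
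\end{proof}

For a space $Y$, define
\[
T_\Lambda(Y)=P_\Lambda(\Z[Y])\text{ \ and \ }T(Y)=T_\Z(Y).
\]
The unit $Y\to T(Y)$ of the adjunction and the map $\Id\to\Lambda$ give $\eta:Y\to T_\Lambda(Y)$. Evaluation on a one-element set gives $u:T_\Lambda(Y)\to\Omega^\infty\Lambda(\Z[Y])$. Formula (\ref{limit}) has two consequences that we use throughout:

\begin{enumerate}
\item[(L1)] $T_\Lambda(Y)$ commutes with limits in the variable $\Lambda$.

\item[(L2)] If all the functors $Y\mapsto\Lambda(\Z[Y^I])$ send a given cone of spaces to a limit cone, or a given map to an equivalence, then so does $T_\Lambda$.
\end{enumerate}

Let $W_r(\overline{\F}_p)$ denote the ring of Witt vectors of length $r$.

\begin{proposition}
\label{resolve}Let $\Lambda$ be admissible.

\begin{enumerate}
\item[\textit{(i)}] $T_\Lambda$ preserves fiber sequences $Y\to Y_1\to Y_0$ with $Y_0$ simply connected.

\item[\textit{(ii)}] If $Y$ is connected, then $T_\Lambda(Y)\simeq\Tot T_\Lambda(\Z^{\bullet+1}Y)$. For $A=W_r(\overline{\F}_p)$ we also have $T_A(Y)\simeq\Tot T_A(\F_p^{\bullet+1}Y)$.

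\item[\textit{(iii)}] If $A$ is a nonzero ring whose only idempotents are $0$ and $1$, then $T_A$ preserves disjoint unions.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Consider the cobar resolution $Y\to Y_1\times Y_0^\bullet$. By the Eilenberg--Moore theorem \cite{EM}, which has no finiteness hypothesis in homology, $\Z[Y]\simeq\Tot\Z[Y_1\times Y_0^\bullet]$. The normalized term of cosimplicial degree $s$ is $2s$-connective, so the connectivity of $\Z[Y]\to\Tot_s\Z[Y_1\times Y_0^\bullet]$ tends to infinity with $s$. Hence an admissible functor preserves this totalization. The same holds for all Cartesian powers of the fiber sequence. By (L2) and Proposition \ref{points}(iii), $T_\Lambda(Y)\simeq\Tot\left(T_\Lambda(Y_1)\times T_\Lambda(Y_0)^\bullet\right)$, which is the required fiber.

(ii) Every functor preserves split cosimplicial objects. Apply this to $M\mapsto\Lambda(M^{\otimes I})$ and use (L2). For the second statement, note that $A[Y^I]$ has a natural finite filtration whose quotients are $\overline{\F}_p\otimes_{\F_p}\F_p[Y]^{\otimes I}$.

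(iii) Let $S=\pi_0Y$. The space $T_A(S)$ is the set of group-like elements of $A[S]$, which is $S$ by the hypothesis on idempotents. For $s\in S$, the component $Y_s$ is the fiber of $Y\to S$ and has a cobar resolution $Y_s\to Y\times S^\bullet\times\{s\}$. The disjoint union of these resolutions is the split resolution $Y\to Y\times S^\bullet\times S$. So on chains each of them is a retract of a split object, and every functor on $\cD$ preserves its totalization. As in (i), the fiber of $T_A(Y)\to S$ over $s$ is $T_A(Y_s)$.
\end{proof}

For $\Bbbk=\Z$ or $\F_p$, let $\cM_\Bbbk$ be the ordinary category of free graded $\Bbbk$-modules concentrated in positive degrees. We regard $M\in\cM_\Bbbk$ as a complex with zero differential and let $K(M)\simeq\Omega^\infty M$ be the associated simplicial module.

\begin{corollary}
\label{reduce}Let $U$ be a functor on connected nilpotent spaces that is equivalent to some $T_\Lambda$ with $\Lambda$ admissible, or to a pullback of three such functors. If a natural map $Y\to U(Y)$ is an equivalence for $Y=K(M)$ whenever $M\in\cM_\Z$, it is an equivalence for all connected nilpotent $Y$. The same holds with both $M$ and $Y$ restricted to finite type.
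\end{corollary}

\begin{proof}
Choosing free resolutions of its homotopy groups exhibits a connected simplicial abelian group as the fiber of a map $K(M_1)\to K(M_0)$, with $M_0$ and $M_1$ free and concentrated in degrees $\geq2$. Proposition \ref{resolve}(i) gives the result for such spaces. Since $Y$ is $\Z$-complete, Proposition \ref{resolve}(ii) gives it for $Y$. Both steps preserve finite type.
\end{proof}

\section{Points of Eilenberg--Mac Lane Spaces}

To control modules of infinite rank we use the cross effects of Eilenberg and Mac Lane \cite{EML}. Let $G$ be a functor from $\cM_\Bbbk$ to abelian groups, and choose a homogeneous basis of $M\in\cM_\Bbbk$. For a finite subset $S$ of the basis, let $M_S$ be its span, and let $e_S:M\to M$ be the coordinate projection onto $M_S$. Since $e_Se_{S'}=e_{S\cap S'}$, the endomorphisms
\[
\sum_{S'\subseteq S}(-1)^{\#(S\smallsetminus S')}G(e_{S'})
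\]
are orthogonal idempotents. Denote their images by $G_S$. Then $G(M_S)=\bigoplus_{S'\subseteq S}G_{S'}$, and $G_S$ is an exact functor of $G$. This functor depends only on the list of degrees of the elements of $S$, which we call the \emph{type} of $S$. The \emph{weight} of $S$ is the sum of these degrees. Only finitely many types have weight below a given bound.

\begin{definition}
The functor $G$ has \textbf{finite weight} if there is an integer $d$ such that, for every $M$ and every homogeneous basis,
\[
G(M)=\bigoplus_{\operatorname{weight}(S)\leq d}G_S.
\]
\end{definition}

Functors of finite weight are closed under kernels, cokernels and extensions. The functor $\pi_qK(M)$ has finite weight. So does $G(M)=H_q(K(M)^I;A)$ for any ring $A$ and finite set $I$. Indeed, homology commutes with filtered colimits, and
\[
G_S=\tilde H_q\Big(\bigwedge\nolimits_{s\in S}K(\Bbbk,|s|)^I;A\Big)
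\]
vanishes when the weight of $S$ exceeds $q$.

We need the following result of Mandell \cite{M1}; see \cite[Section 2]{DAG} for an account in the present language.\smallskip

\noindent(M) \textit{Let $k=\overline{\F}_p$ and $K=K(\Z/p,n)$ with $n\geq1$. Then evaluation $K\to\Map_{\CAlg_k}(k^K,k)$ is an equivalence, and the cotangent complex of $k^K$ over $k$ vanishes.}\smallskip

\noindent Both assertions come from his presentation of $k^K$ as the free $E_\infty$-algebra on a class $x$ with one cell attached to kill $x-P^0x$.

\begin{proposition}
\label{padic}Let $A=W_r(\overline{\F}_p)$. Then $\eta:Y\to T_A(Y)$ is an equivalence for every connected $\F_p$-complete space $Y$.
\end{proposition}

\begin{proof}
By Proposition \ref{resolve}(ii), we may assume that $Y=K(M)$ with $M\in\cM_{\F_p}$.

\emph{Step 1: $M$ is finite dimensional.} Since $T_A$ preserves products, we may take $Y=K(\Z/p,n)$. A connective complex $N\in\cD$ with finitely generated homology groups is both the sum and the product of the perfect complexes $\Sigma^qH_q(N)$. It follows that $A$-linear duality is symmetric monoidal and fully faithful on complexes of the form $A\otimes N$. Consequently
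\begin{equation}
T_A(Y)\simeq\Map_{\CAlg_A}(A^Y,A)\simeq\Map_{\CAlg_\Z}(\Z^Y,A),
\label{dual}
\end{equation}
and this holds for every ring $A$ and every $Y$ of finite type. The case $r=1$ is now (M). The square-zero extension $W_{r+1}(k)\to W_r(k)$ is a pullback of $k\to k\oplus\Sigma k$ in $\CAlg_\Z$. The latter map induces an equivalence on $\Map_{\CAlg_\Z}(\Z^Y,-)$, because the cotangent complex of $k^Y$ vanishes. The claim follows by induction on $r$.

\emph{Step 2: A tower of approximations.} The nerve of $\cF^\otimes$ is countable, so it is the union of finite simplicial subsets $N_1\subseteq N_2\subseteq\cdots$. Let $T_j(M)$ be the limit over $N_j$ of the diagram (\ref{limit}) for $D=\Z[K(M)]$. The base point of $K(M)$ makes this a diagram of pointed spaces, naturally in $M$. Let $\Phi_j(M)$ be the fiber of $K(M)\to T_j(M)$. Then $\Phi(M)=\lim_j\Phi_j(M)$ is the fiber of $\eta$.

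We claim that for $i\geq2$, the functor $\pi_i\Phi_j$ has finite weight and takes countable values on finite dimensional modules. The higher homotopy groups of the terms of (\ref{limit}) are finite sums of groups $H_q(K(M)^I;A)$. These have both properties, since $A$ is countable. Adding a vertex to a finite indexing complex multiplies the limit by a term of the diagram. Attaching an $s$-simplex with $s\geq1$ changes the limit by a fibration whose fiber is the $s$-fold loop space of a term. The long exact sequences therefore give both properties for $\pi_iT_j$, and then for $\pi_i\Phi_j$.

\emph{Step 3: The tower is pro-zero.} Fix $i\geq2$ and write $G^j=\pi_i\Phi_j$. If $M$ is finite dimensional, $\Phi(M)$ is contractible by Step 1, and the Milnor sequences give
\[
\lim\nolimits_jG^j(M)=\lim\nolimits_j^1G^j(M)=0.
\]
By a theorem of Gray \cite{Gray}, a tower of countable abelian groups with vanishing $\lim^1$ satisfies the Mittag-Leffler condition. Since the limit also vanishes, the tower is pro-zero: for each $j$ there is a $j'>j$ such that $G^{j'}(M)\to G^j(M)$ is zero. In particular, the tower $\{G_S^j\}_j$ is pro-zero for every type of $S$.

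Now let $M$ be arbitrary, and fix $j$. Since $G^j$ has finite weight, $G_S^j\neq0$ for only finitely many types. Choose one $j'$ such that $G_S^{j'}\to G_S^j$ is zero for all of them. The map $G^{j'}(M)\to G^j(M)$ is the direct sum of the maps $G_S^{j'}\to G_S^j$, so it is zero. Thus the tower is pro-zero for every $M$, and the Milnor sequences give $\pi_i\Phi(M)=0$ for $i\geq2$.

\emph{Step 4: Low degrees.} By Step 3, $\Omega^3\eta$ is an equivalence for every $M$. By Proposition \ref{resolve}(i), the map $\eta$ for $M$ is the map $\Omega^3\eta$ for $\Sigma^3M$.
\end{proof}

\begin{remark}
For $r=1$ and nilpotent $Y$, Proposition \ref{padic} is the full faithfulness theorem of Bachmann and Burklund \cite{BB} over $\overline{\F}_p$, and the passage to Witt vectors is closely related to \cite{Riedel}. We do not claim these cases as new. The proof above makes the present paper independent of both.
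\end{remark}

For connective $M\in\cD$, the map $u$ and the counit $\Z[\Omega^\infty M]\to M$ define the \emph{linearization}
\[
\ell:T_\Lambda(\Omega^\infty M)\to\Omega^\infty\Lambda(M).
\]
It is natural in $\Lambda$ and $M$, and $\ell\eta$ is induced by $M\to\Lambda(M)$.

\begin{proposition}
\label{rational}If $\Lambda$ is admissible and rational, then $\ell$ is an equivalence for every $M\in\cM_\Z$.
\end{proposition}

\begin{proof}
Consider the map of simplicial abelian groups
\begin{equation}
\Z[K(M)]\to\Z\oplus K(M),\qquad[a]\mapsto(1,a),
\label{firstorder}
\end{equation}
and let $J(M)$ be its fiber. Let $\psi$ denote any map induced by $2:M\to M$.

\emph{Step 1: $\psi-2$ is an equivalence on $\Lambda(J(M))$.} When $M$ has finite rank, $H_qJ(M)$ is finitely generated and
\[
\Q\otimes H_*J(M)=\bigoplus\nolimits_{w\geq2}\operatorname{Sym}^w(\Q\otimes M),
\]
where $\psi$ acts on the $w^{th}$ summand by $2^w$. So the kernel and cokernel of $\psi-2$ on $H_qJ(M)$ are finite in this case. They are also functors of finite weight. Hence for arbitrary $M$, each is a direct sum of finite groups drawn from a finite list. It follows that every homology group of the cofiber $N$ of $\psi-2:J(M)\to J(M)$ has finite exponent. Since $\Lambda$ is exact and rational, $\Lambda(\tau_{\leq q}N)=0$. Thus $\Lambda(N)\simeq\Lambda(\tau_{>q}N)$ is $q$-connected for every $q$, and $\Lambda(N)=0$.

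\emph{Step 2: The fiber of $\ell$.} For abelian groups $V$ and $V'$, there is a map
\[
(\Z\oplus V)\otimes(\Z\oplus V')\to\Z\oplus V\oplus V'
\]
that discards $V\otimes V'$. These maps make $I\mapsto\Z\oplus K(M)^I$ a lax symmetric monoidal functor on $\cF$, and (\ref{firstorder}) defines a monoidal transformation to it from $I\mapsto\Z[K(M)^I]$. Apply $\Omega^\infty\Lambda$ and take fibers over $1\in\Omega^\infty\Lambda(\Z)$. We obtain a monoidal transformation, natural in $M$,
\[
\bar E_{\Z[K(M)]}\to E',\qquad E'(I)\simeq\Omega^\infty\Lambda(M^I).
\]
Restriction $E'(I\sqcup I')\to E'(I)\times E'(I')$ is an equivalence, and it is left inverse to the lax structure map. So $E'$ is a coalgebra in $\cS$, and the space of monoidal transformations $*\to E'$ is its underlying space $\Omega^\infty\Lambda(M)$. By Proposition \ref{points}(iv), the map induced on limits over $\cF^\otimes$ is $\ell$. Consequently, the fiber $\Psi(M)$ of $\ell$ is the limit of a diagram of pointed spaces, natural in $M$, whose higher homotopy groups are finite sums of groups $\pi_q\Lambda(J(M^I))$.

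\emph{Step 3: Comparison of weights.} Loop this diagram once, and use the loop multiplication to form its self-map $x\mapsto\psi(x)x^{-2}$. By Step 1, this is an equivalence on each term, and hence on the limit. Thus $\psi-2$ is bijective on $\pi_i\Psi(M)$ for $i\geq2$. On the other hand, $\Psi$ preserves finite products by Proposition \ref{points}(iii). So $\pi_i\Psi$ is an additive functor, and $\psi-2$ acts on it by zero. Therefore $\pi_i\Psi(M)=0$ for $i\geq2$, and $\Omega^3\ell$ is an equivalence. Replace $M$ by $\Sigma^3M$ and apply Proposition \ref{resolve}(i).
\end{proof}

Note that Proposition \ref{rational} applies to $\Q C$, which preserves neither infinite sums nor infinite products.

\section{Integral Points Computed}

Let $\W=\prod_pW(\overline{\F}_p)$, and let $\varphi$ be its Frobenius automorphism. The map $\varphi-1$ is surjective with kernel $\widehat\Z$, so the homotopy fixed points of the action of $\Z$ generated by $\varphi$ are $\W^{h\varphi}\simeq\widehat\Z$. Define an admissible coefficient functor with an action of $\varphi$ by
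\[
W(M)=C(\W\otimes\widehat M)\simeq\prod\nolimits_p\lim\nolimits_rW_r(\overline{\F}_p)\otimes M.
\]
The natural map $C\to W$ is equivariant for the trivial action on $C$, and induces $C\simeq W^{h\varphi}$.

Let $Y$ be connected and nilpotent. By (L2), $T_C(Y)\to T_C(\widehat Y)$ is an equivalence. Hence the map $\eta$ for $\widehat Y$ gives a natural map
\[
\hat\eta:\widehat Y\to T_C(Y),
\]
whose restriction to $Y$ is $\eta$.

\begin{proposition}
\label{corners}Let $Y$ be connected and nilpotent.

\begin{enumerate}
\item[\textit{(i)}] The composite $\widehat Y\to T_C(Y)\to T_W(Y)$ is an equivalence.

\item[\textit{(ii)}] The map $Y\to T_\Q(Y)\times_{T_{\Q C}(Y)}\widehat Y$ is an equivalence.
\end{enumerate}
\end{proposition}

\begin{proof}
For $A=W_r(\overline{\F}_p)$, (L2) and Proposition \ref{padic} give
\[
T_A(Y)\simeq T_A(\widehat Y)\simeq T_A(Y_p)\simeq Y_p.
\]
Under this identification $\widehat Y\to T_A(Y)$ is the projection. Part (i) follows from (L1).

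By (i), Corollary \ref{reduce} applies to the pullback in (ii), so we may take $Y=K(M)$ with $M\in\cM_\Z$. By Proposition \ref{rational}, the three spaces in the pullback are connected, and their $n^{th}$ homotopy groups are $\Q\otimes M_n$, $\Q\otimes\widehat M_n$ and $\widehat M_n$. The map from the third group to the second factors through the endomorphism of $\widehat M_n$ induced by $\ell\hat\eta$. This endomorphism is the identity on $M_n$. Since $\widehat M_n/M_n$ is divisible and $\widehat M_n$ has no nonzero divisible subgroup, it is the identity. Part (ii) now follows from the exact sequence
\[
0\to M_n\to(\Q\otimes M_n)\oplus\widehat M_n\to\Q\otimes\widehat M_n\to0.\qedhere
\]
\end{proof}

For a space $Y$ with nilpotent components, define
\[
Y^\sharp=Y\times_{\widehat Y}\cL\widehat Y.
\]
A point of $Y^\sharp$ is a point of $Y$ together with a loop at its image in $\widehat Y$. Let $\mathrm{pr}:Y^\sharp\to Y$ be the projection, and let $\sigma:Y\to Y^\sharp$ be the section given by constant loops.

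\begin{theorem}
\label{integral}On spaces with nilpotent components there is a natural equivalence $\theta:Y^\sharp\to T(Y)$, together with natural homotopies

\begin{enumerate}
\item[\textit{(i)}] $\theta\circ\sigma\simeq\eta:Y\to T(Y)$ and

\item[\textit{(ii)}] $u\circ\theta\simeq u\circ\eta\circ\mathrm{pr}:Y^\sharp\to\Omega^\infty\Z[Y]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Both functors preserve disjoint unions, the second by Proposition \ref{resolve}(iii). So it suffices to construct $\theta$ and the homotopies on connected nilpotent spaces.

\emph{Step 1: Two augmentations.} The algebra $\Z^{S^1}$ is the algebra of homotopy fixed points of the trivial action of $\Z$ on $\Z$. We have two maps of $E_\infty$-algebras
\[
\ev:\Z^{S^1}\to\Z\to\widehat\Z\text{ \ and \ }e:\Z^{S^1}\to\W^{h\varphi}\simeq\widehat\Z.
\]
As a complex under $\Z$, the source is $\Z\oplus\Sigma^{-1}\Z$. Since $\pi_{-1}\widehat\Z=0$, we may choose a homotopy $h_0:\ev\simeq e$ of maps of complexes under $\Z$. Moreover, $\Q\otimes\Z^{S^1}$ is the free $E_\infty$-algebra over $\Q$ on $\Sigma^{-1}\Q$. So the space of $E_\infty$-maps $\Z^{S^1}\to\Q\otimes\widehat\Z$ is equivalent to the space of maps of complexes under $\Z$. Thus the image of $h_0$ in $\Q\otimes\widehat\Z$ underlies a homotopy $h$ of $E_\infty$-maps.

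\emph{Step 2: The induced transformations.} Let $C^{S^1}$ be the limit of the constant diagram $C$ over $S^1$. An $E_\infty$-map $a:\Z^{S^1}\to\widehat\Z$ induces a monoidal transformation under $C$,
\[
a_*:C^{S^1}(M)\simeq\Z^{S^1}\otimes\widehat M\xrightarrow{a\otimes1}\widehat\Z\otimes\widehat M\to C(\widehat\Z\otimes\widehat M)\simeq C(M).
\]
The transformation $\ev_*$ is evaluation at the base point of $S^1$. The transformation $e_*$ is obtained from $C\to W$ by taking homotopy fixed points, since this finite limit commutes with tensor products and completion. The composite of $a_*$ with $q:C\to\Q C$ depends only on the composite $\Z^{S^1}\to\Q\otimes\widehat\Z$. So $h$ induces a monoidal homotopy
\[
h_*:q\circ\ev_*\simeq q\circ e_*
\]
under $C$. After forgetting monoidal structures, $h_*$ lifts to the homotopy $\ev_*\simeq e_*$ induced by $h_0$.

Form the following pullback along $\ev_*$, and rewrite it using (\ref{square}):
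\[
L=\Id\times_CC^{S^1}\simeq\Q\times_{\Q C}C^{S^1}.
\]
The identity maps of $\Q$ and $\Q C$, the map $e_*$, and the homotopy $h_*$ define a monoidal transformation
\[
\varepsilon:L\to\Q\times_{\Q C}C\simeq\Id.
\]
Since $e_*$ and $h_*$ are defined under $C$, the composite $\Id\to L\to\Id$ is homotopic to the identity. Since $h_*$ lifts, the natural transformation underlying $\varepsilon$ is homotopic to the projection $L\to\Id$.

\emph{Step 3: The equivalence.} Using (L1), define $\theta$ as the composite
\[
Y\times_{\widehat Y}\cL\widehat Y\xrightarrow{(\eta,\cL\hat\eta)}T(Y)\times_{T_C(Y)}\cL T_C(Y)\simeq T_L(Y)\xrightarrow{\varepsilon}T(Y).
\]
The two properties of $\varepsilon$ give (i) and (ii). By Proposition \ref{corners}(ii), $\theta$ is a map of pullbacks
\[
T_\Q(Y)\times_{T_{\Q C}(Y)}\cL\widehat Y\longrightarrow T_\Q(Y)\times_{T_{\Q C}(Y)}T_C(Y).
\]
It is the identity on the two rational corners, and on the third it is
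\[
\cL\widehat Y\to\cL T_C(Y)\to T_W(Y)^{h\varphi}\simeq T_C(Y).
\]
This is the map on homotopy fixed points induced by $\widehat Y\to T_C(Y)\to T_W(Y)$, where $\Z$ acts trivially on the first two spaces. It is an equivalence by Proposition \ref{corners}(i).
\end{proof}

\section{Recovery of Homotopy Type}

The naturality in Theorem \ref{integral} allows us to apply it to diagrams, and this is how we reach spaces that are not nilpotent.

\begin{theorem}
\label{diagram}Let $\mathcal J$ be a small category, let $X,Y:\mathcal J\to\cS$ be diagrams, and assume that the values of $Y$ have nilpotent components.

\begin{enumerate}
\item[\textit{(i)}] There is a natural equivalence between spaces of maps of diagrams
\[
\Map_{\Coalg_\Z}(\Z[X],\Z[Y])\simeq\Map(X,Y)\times_{\Map(X,\widehat Y)}\cL\Map(X,\widehat Y).
\]
It sends $\Z[f]$ to $f$ with the constant loop.

\item[\textit{(ii)}] If $F$ corresponds to $(f,\gamma)$, then $F\simeq\Z[f]$ as maps of diagrams of complexes.

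\item[\textit{(iii)}] If the values of $X$ also have nilpotent components, and $\Z[X]\simeq\Z[Y]$ as diagrams of coalgebras, then $X\simeq Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
By adjunction and Theorem \ref{integral}, the left side of (i) is $\Map(X,T(Y))\simeq\Map(X,Y^\sharp)$, which is the right side. The statement about $\Z[f]$ is Theorem \ref{integral}(i). The map of complexes underlying $F$ is adjoint to the composite of $X\to T(Y)$ with $u$, so (ii) follows from Theorem \ref{integral}(ii). If $F$ is an equivalence, then each value of $f$ is a homology isomorphism by (ii). It is therefore bijective on components, and it is an equivalence on each component because nilpotent spaces are $\Z$-complete.
\end{proof}

Taking $\mathcal J$ to be a point gives Mandell's theorem \cite{M2}, in its chain form, without the finite type hypothesis:

\begin{corollary}
Two nilpotent spaces are weakly equivalent if and only if their integral chains are equivalent as $E_\infty$-coalgebras.
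\end{corollary}

The components of a loop space are simple, whatever the fundamental group of the original space. Completing the components of $(\Omega Y)^\bullet$ gives a group object in $\cS$, since completion preserves finite products and $\pi_0$. Its classifying space is the space $Y^\natural$ of the Introduction. We obtain our main result:

\begin{theorem}
\label{main}Let $X$ and $Y$ be arbitrary pointed connected spaces.

\begin{enumerate}
\item[\textit{(i)}] \textup{(Classification)} There is a natural equivalence
\[
\Map_{\Bialg_\Z}(\Z[\Omega X],\Z[\Omega Y])\simeq\Map_*(X,Y)\times_{\Map_*(X,Y^\natural)}\cL\Map_*(X,Y^\natural).
\]

\item[\textit{(ii)}] \textup{(Realization)} The morphism corresponding to $(f,\gamma)$ is chain homotopic to $\Z[\Omega f]$, and it is the morphism $\Z[\Omega f]$ when $\gamma$ is constant.

\item[\textit{(iii)}] \textup{(Completeness)} $X$ and $Y$ are weakly equivalent if and only if $\Z[\Omega X]$ and $\Z[\Omega Y]$ are equivalent as bialgebras.
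\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem \ref{diagram} to the simplicial spaces $(\Omega X)^\bullet$ and $(\Omega Y)^\bullet$. Maps of the associated simplicial coalgebras are, by definition, bialgebra morphisms. The functor $X\mapsto(\Omega X)^\bullet$ from pointed connected spaces to simplicial spaces is fully faithful, and the completion of $(\Omega Y)^\bullet$ is $(\Omega Y^\natural)^\bullet$. So the three parts of Theorem \ref{diagram} give the three assertions.
\end{proof}

\section{Applications and Examples}

We begin with an example showing that the higher cocommutativity in Theorem \ref{main} cannot be omitted.

\begin{example}
\label{incomplete}Let $Z$ be either $\Sigma\mathbb CP^2$ or $S^3\vee S^5$. Its reduced homology is free on classes of degrees $3$ and $5$. An $A_\infty$-coalgebra operation with $n\geq2$ outputs has degree $n-2$, and $5+(n-2)<3n$. So all such operations vanish on $\tilde H_*(Z)$. By the Bott--Samelson theorem for $A_\infty$-bialgebras \cite[Theorem 4]{SU}, both choices give the same $A_\infty$-bialgebra $H_*(\Omega\Sigma Z;\Z)$, namely a primitively generated tensor algebra without higher operations. But $Sq^2$ distinguishes $\Sigma^2\mathbb CP^2$ from $S^4\vee S^6$. By Theorem \ref{main}, their loop space chains are inequivalent as bialgebras in the sense of Definition \ref{bialg}.
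\end{example}

\begin{example}
Take $X=S^n$ with $n\geq1$. Since the components of $\Omega^nY^\natural$ are simple, homotopy classes of morphisms $\Z[\Omega S^n]\to\Z[\Omega Y]$ correspond to elements of $\pi_n(Y)\times\pi_{n+1}(Y^\natural)$. For $n=1$ and $Y=S^1\vee S^2$, this set is the product of $\Z$ with the completion of the free abelian group $\Z[t,t^{-1}]$. That completion is strictly larger than $\widehat\Z[t,t^{-1}]$, so the answer is not the union of the contributions from finitely generated subgroups of $\pi_2Y$.
\end{example}

Our first application concerns the chains on $X$ itself. A simplicial cocommutative coalgebra $D$ over $\Z$ is \emph{connected} if $D_0=\Z$, and \emph{flat} if every $D_n$ is flat. Its normalized chains form a DG coalgebra $ND$ with cobar construction $\Omega ND$. A map $D\to D'$ is an \emph{$\Omega$-quasi-isomorphism} if $\Omega ND\to\Omega ND'$ is a quasi-isomorphism.

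Rivera, Wierstra and Zeinalian \cite{RWZ} associate with a connected $D$, functorially, an ordinary cocommutative bialgebra $\pi(D)=H_0(\Omega ND)$ and a simplicial cocommutative coalgebra $\tilde D$. The latter is a twisted tensor product with $\tilde D_n=D_n\otimes\pi(D)$, on which $\pi(D)$ acts by multiplication in the second factor. For the simplicial coalgebra $\Z X$ of a reduced Kan complex $X$, these objects are the group ring of $\pi_1X$ and the simplicial coalgebra $\Z\tilde X$ of the universal cover. An $\Omega$-quasi-isomorphism of flat connected coalgebras induces an isomorphism on $\pi(D)$ and a quasi-isomorphism on $\tilde D$, since $N\tilde D$ computes the derived tensor product $\Z\otimes_{\Omega ND}\pi(D)$. We can now prove their conjecture.

\begin{theorem}
\label{simplicial}Let $X$ and $Y$ be reduced Kan complexes. If $\Z X$ and $\Z Y$ are joined by a zigzag of $\Omega$-quasi-isomorphisms of flat connected simplicial cocommutative coalgebras, then $X$ and $Y$ are homotopy equivalent.
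\end{theorem}

\begin{proof}
The zigzag identifies all of the bialgebras $\pi(D)$. Hence it identifies their group-like elements with a single group $G\cong\pi_1X\cong\pi_1Y$. This group acts on each $\tilde D$ by coalgebra automorphisms, and we obtain a zigzag of $G$-equivariant quasi-isomorphisms of flat simplicial coalgebras from $\Z\tilde X$ to $\Z\tilde Y$. The functor from flat simplicial abelian groups to $\cD$ is symmetric monoidal. So $\Z[\tilde X]\simeq\Z[\tilde Y]$ as diagrams $BG\to\Coalg_\Z$. By Theorem \ref{diagram}(iii), $\tilde X\simeq\tilde Y$ as diagrams $BG\to\cS$, and their colimits are $X$ and $Y$.
\end{proof}

Our second application removes the loops $\gamma$ in Theorem \ref{main} by a change of ground ring. Let $\A=\Q\otimes\W$. Then $\varphi-1$ is surjective on $\A$, with kernel $\Q\otimes\widehat\Z=\Q+\widehat\Z$.

\begin{proposition}
\label{complement}There is a $\Q$-subalgebra $B\subset\A$ such that $B+\widehat\Z=\A$ and $B\cap\widehat\Z=\Z$.
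\end{proposition}

\begin{proof}
It suffices to find $B$ such that $(\varphi-1)B=\A$ and the only elements of $B$ fixed by $\varphi$ are the rational numbers. Index the elements of $\A$ as $c_\alpha$ with $\alpha<2^{\aleph_0}$. We construct an increasing chain of $\Q$-subalgebras $B_\alpha$ of cardinality at most $|\alpha|+\aleph_0$, whose fixed elements are rational, such that $c_\alpha\in(\varphi-1)B_{\alpha+1}$. Their union is the required $B$.

Set $B_0=\Q$, and take unions at limit ordinals. Given $B_\alpha$, write $c=c_\alpha$. If $c\in(\varphi-1)B_\alpha$, set $B_{\alpha+1}=B_\alpha$. Otherwise, for each $f=\sum a_it^i\in B_\alpha[t]$ of degree $n\geq1$, consider
\[
g_f(t)=\sum\varphi(a_i)(t+c)^i-f(t)\in\A[t].
\]
We claim that $g_f\neq0$. If the coefficient of $t^n$ vanishes, then $a_n$ is fixed, and hence is a nonzero rational number. If the coefficient of $t^{n-1}$ vanishes too, then $c=(\varphi-1)\left(-a_{n-1}/(na_n)\right)$, contrary to assumption.

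Choose $b_0\in\A$ with $\varphi(b_0)=b_0+c$. The ring $\A$ embeds in the product of the fields $W(\overline{\F}_p)[1/p]$. For each $p$, the nonzero $p$-components of the polynomials $g_f$ have fewer than $2^{\aleph_0}$ roots altogether. So we may choose $d\in\widehat\Z$ such that, for every $p$, the $p$-component of $b=b_0+d$ is none of these roots. Then $\varphi(b)=b+c$, and
\[
\varphi(f(b))-f(b)=g_f(b)\neq0
\]
for every nonconstant $f$. Thus $B_{\alpha+1}=B_\alpha[b]$ has no new fixed elements.
\end{proof}

\begin{theorem}
\label{ring}Let $R=B\cap\W$, where $B$ is as in Proposition \ref{complement}.

\begin{enumerate}
\item[\textit{(i)}] For every space $X$ and every connected nilpotent space $Y$ of finite type, the chain and cochain functors induce equivalences
\[
\Map(X,Y)\simeq\Map_{\Coalg_R}(R[X],R[Y])\simeq\Map_{\CAlg_R}(R^Y,R^X).
\]

\item[\textit{(ii)}] Let $X$ and $Y$ be pointed connected spaces with arbitrary fundamental groups. If $\pi_nY$ is finitely generated for every $n\geq2$, then
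\[
\Map_*(X,Y)\simeq\Map_{\Bialg_R}(R[\Omega X],R[\Omega Y]).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Since $B+\W=\A$, the ring $R$ is the homotopy pullback $B\times_\A\W$. By (L1),
\[
T_R(Y)\simeq T_B(Y)\times_{T_\A(Y)}T_\W(Y).
\]
Let $Y=K(M)$ with $M\in\cM_\Z$ of finite type. The complexes $\W\otimes\Z[Y^I]$ are then complete, so $T_\W(Y)\simeq T_W(Y)\simeq\widehat Y$ by Proposition \ref{corners}(i). As in the proof of Proposition \ref{corners}(ii), linearization induces the standard inclusion $\widehat\Z\otimes M_n\to\W\otimes M_n$. Proposition \ref{rational} identifies the other two corners with $\Omega^\infty(B\otimes M)$ and $\Omega^\infty(\A\otimes M)$. By Proposition \ref{complement}, the sequence
\[
0\to M_n\to(B\otimes M_n)\oplus(\widehat\Z\otimes M_n)\to\A\otimes M_n\to0
\]
is exact. Hence $\eta:Y\to T_R(Y)$ is an equivalence. By Corollary \ref{reduce}, it is an equivalence for all connected nilpotent $Y$ of finite type. Together with (\ref{dual}), this proves (i) when $X$ is a point. The general case follows because all three functors of $X$ send colimits to limits.

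Every idempotent of $\A$ is fixed by $\varphi$, so the only idempotents of $R$ are $0$ and $1$. Under the hypothesis of (ii), the components of each $(\Omega Y)^n$ are simple and of finite type. Proposition \ref{resolve}(iii) gives $(\Omega Y)^\bullet\simeq T_R((\Omega Y)^\bullet)$, and (ii) follows by adjunction.
\end{proof}

The ring $R$ is not canonical, and its construction uses the axiom of choice. The finiteness hypothesis in Theorem \ref{ring}, however, cannot be removed by a better choice.

\begin{theorem}
\label{nogo}There is no ring $A$ for which $A[-]:\cS\to\Coalg_A$ is fully faithful on all simply connected spaces.
\end{theorem}

\begin{proof}
Suppose that $A$ is such a ring. Then $\eta:Y\to T_A(Y)$ is an equivalence for all simply connected $Y$. Let $V$ be free abelian of countably infinite rank, and let $\Psi_\Lambda$ be the fiber of the linearization $T_\Lambda(K(V,4))\to\Omega^\infty\Lambda(\Sigma^4V)$. Then $\Psi_A$ is the fiber of $K(V,4)\to K(A\otimes V,4)$. Thus
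\[
\pi_4\Psi_A=\ker(\Z\to A)\otimes V\text{ \ and \ }\pi_3\Psi_A=H\otimes V,\text{ where }H=\operatorname{coker}(\Z\to A).
\]

Let $\Lambda(M)=C(A\otimes M)$. The arithmetic square, (L1) and Proposition \ref{rational} give $\Psi_A\simeq\Psi_\Lambda$. By (\ref{limit}), the latter is an iterated limit of spaces $\Omega^\infty N$ with $N$ complete. So the space of pointed maps from the rational $2$-sphere to $\Psi_A$ is contractible. It follows that $\Hom(\Q,-)$ and $\Ext(\Q,-)$ vanish on $\pi_3\Psi_A$ and $\pi_4\Psi_A$.

Since $\Ext(\Q,\Z)\neq0$, the map $\Z\to A$ is injective. Since $\Hom(\Q,\prod H)=0$ and $\Ext(\Q,\bigoplus H)=0$, we have $\Hom(\Q,\prod H/\bigoplus H)=0$, the product and sum being countable. This forces $H$ to have finite exponent. For otherwise we could choose $x_i\in H$ with $i!\,x_i\neq0$, and $a\mapsto(a\,i!\,x_i)_{i\gg0}$ would be a nonzero homomorphism from $\Q$.

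Now let $p$ be a prime not dividing the exponent of $H$, and let $Y=K(\Z/p,4)$. Then $\Z\to A$ induces an isomorphism on the reduced homology of every $Y^I$. By Proposition \ref{points}(iv) and Theorem \ref{integral}, $T_A(Y)\simeq T(Y)\simeq\cL Y$. But $\pi_3\cL Y=\Z/p$, whereas $\pi_3Y=0$. This contradicts $Y\simeq T_A(Y)$.
\end{proof}

We have not characterized the bialgebras that arise from spaces. Nor have we shown that the assignment $F\mapsto f$ of Theorem \ref{main}, which is natural for maps of spaces, respects composition of arbitrary bialgebra morphisms. We expect that it does:

\begin{conjecture}
The assignment $F\mapsto f$ extends to a functor from the full subcategory of $\Bialg_\Z$ spanned by the objects $\Z[\Omega X]$ to pointed connected spaces, and this functor is left inverse to $X\mapsto\Z[\Omega X]$.
\end{conjecture}

\end{document}
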